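\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.}}{\hfill$\Box$\par\medskip}
\newenvironment{remark}{\par\medskip\noindent{\bf Remark.}}{\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\pv}{\mathrm{p.v.}\!}

\title{{\bf Paraconformal structures, closed null geodesics and Guillemin's deformation problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
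A paraconformal structure in dimension three is a conformal Lorentzian structure. It is called Zollfrei if its null geodesics are closed and form a fibration. We prove that every smooth infinitesimal Zollfrei deformation of the compactified Minkowski space $M_{2,1}$ is tangent to a smooth family of Zollfrei metrics. The same holds for every closed time-oriented Zollfrei three-manifold whose light ray transform is surjective. We show that the cokernel of the transform is always finite-dimensional. It vanishes if the null geodesics reverse orientation or if a finite cover has a conformal Killing field. As an application we obtain spacetimes which are not conformally flat and in which every light cone refocuses to a point.
\end{abstract}

\section{Introduction}

Paraconformal structures live on the solution spaces of ordinary differential equations (ODEs) with vanishing W\"unschmann invariants \cite{Ch,B,DT}. Their local theory is well developed. Kry\'nski \cite{K} characterised the structures that come from ODEs. He also found invariants detecting the totally geodesic ones, which have a two-dimensional twistor space in the sense of Hitchin \cite{Hi}. Ferapontov and Kruglikov \cite{FK} determined the functional freedom of the W\"unschmann conditions. Much less is known about the global real problem, in which the twistor space is required to be a closed manifold.

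For projective structures on surfaces and for Einstein-Weyl structures the global problem was treated by LeBrun and Mason \cite{LM1,LM2}. The first case contains the Zoll metrics on $S^2$, for which Guillemin \cite{G1} had proved that every infinitesimal deformation of the round metric is integrable.

A general paraconformal structure in dimension three has no two-dimensional twistor space. Its place is taken by the contact manifold of null geodesics, and the global problem leads to the \emph{Zollfrei} structures, whose null geodesics are all closed. The basic example is the compactified Minkowski space
\begin{equation}\label{eq_mink}
M_{2,1}=(S^2\times\R)/\sigma,\qquad \sigma(x,t)=(-x,t+\pi),\qquad g_0=-dt^2+g_{S^2}.
\end{equation}
It corresponds to the equation $x'''=0$, and its deformations are the subject of Guillemin's monograph \cite{G2}. The linearised Zollfrei condition says that the variation of the metric lies in the kernel of the light ray transform. By \emph{Guillemin's deformation problem} we mean the question whether every element of this kernel is tangent to a family of Zollfrei metrics. The method of \cite{G1} depends on the ellipticity of the Radon transform, whereas the light ray transform degenerates at null covectors \cite{G2,GU}. To our knowledge the question has not been answered for $M_{2,1}$ or for any other Zollfrei three-manifold.

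Our main results are Theorems \ref{thm_range} and \ref{thm_main}. They give a positive answer for $M_{2,1}$, for its finite covers, for the products of Zoll surfaces with a circle, and for the Zollfrei metrics found by Suhr \cite{S} on non-trivial circle bundles. In all these cases the non-trivial deformations form an infinite-dimensional space (Proposition \ref{prop_inf}). Corollary \ref{cor_focus} shows that Green's theorem on Wiedersehen surfaces \cite{Gr} does not extend to time-dependent metrics.

Section \ref{sec_hilbert} contains the key observation: the Hilbert transform along the conics of the paraconformal structure commutes with the null geodesic flow modulo variations of the metric. This is a Lorentzian counterpart of the commutator formula of Pestov and Uhlmann \cite{PU2}, and the operator $1+S^2$ below is modelled on their inversion formula \cite{PU1}. In Section \ref{sec_lin} we turn the observation into an approximate inverse for the Nash-Moser theorem, which settles the case of $M_{2,1}$. The use of canonical transformations as unknowns follows \cite{G1}, and the use of quadratic errors follows Ambrozio, Marques and Neves \cite{AMN}. Section \ref{sec_gen} treats the general case. It needs an estimate for a singular Radon transform, proved in Appendix \ref{ap} by the scaling method of \cite{CNSW}. Section \ref{sec_ex} contains the applications.

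\section{Zollfrei structures}\label{sec_zoll}

Let $M$ be a closed connected manifold of dimension three. All metrics are smooth, time-oriented and of signature $(-++)$. We describe a metric $g$ by the function $p(\xi)=g^{-1}(\xi,\xi)$ on $T^*M$. The Hamiltonian vector field of a function $f$ is denoted $X_f$, and $\alpha$ is the tautological one-form.

Let $N_p$ be the set of null covectors which are positive on future timelike vectors, and let $E_p=N_p/\R_+$. The fibres of $E_p\to M$ are the conics of the paraconformal structure and will be called \emph{skies}. The field $X_p$ is tangent to $N_p$ and defines a foliation of $E_p$. Its leaves, called \emph{rays}, project to the null geodesics.

\begin{definition}
A metric is \emph{Zollfrei} if its rays are the fibres of a circle bundle $\pi\colon E_p\to P$. A \emph{Zollfrei deformation} is a smooth family of Zollfrei metrics whose fibrations depend smoothly on the parameter.
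\end{definition}

We shall need oriented skies. Therefore we lift everything to the orientation double cover $\hat M$, which consists of two copies of $M$ if $M$ is orientable. The lifted rays again form a circle bundle. From now on $g_0$ is a fixed Zollfrei metric, $N$, $E$ and $P$ denote the corresponding spaces for $\hat M$, and $X=X_{p_0}|_N$. An object is \emph{even} or \emph{odd} according to its behaviour under the deck transformation.

Fix a future timelike vector field on $M$. For $p$ close to $p_0$ we normalise it to a unit field $e_0$ and complete it locally to an oriented orthonormal frame. On $N_p$ we write
$$
\xi(e_0)=\varrho,\qquad \xi(e_1)+i\xi(e_2)=\varrho e^{i\theta}.
$$
The field $V=\partial_\theta$ is globally defined on $E_p$. It is odd and generates a free circle action.

\begin{lemma}\label{lemma_contact}
The orbits of $X$ in $N$ are closed. The kernel of $\alpha$ descends to a contact distribution $\DD$ on $P$, and the skies project to immersed Legendrian curves. The map $\ell(e)=\R_+\,d\pi(V(e))$ sends each ray $\pi^{-1}(y)$ onto the circle of directions in $\DD_y$ as a smooth covering.
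\end{lemma}
\begin{proof}
On $N$ we have $\alpha(X)=0$ and $i_Xd\alpha=0$. Thus $\alpha$ defines a map $N\to T^*P\setminus 0$ which is constant on the orbits and commutes with dilations. This gives $\DD$. It also shows that an orbit which closes in $E$ closes in $N$.

Let $X'$ be the generator of the rays which projects to $k=-e_0+\cos\theta\, e_1+\sin\theta\, e_2$. Then $[V,X']$ and $[V,[V,X']]$ project to $\partial_\theta k$ and $\partial^2_\theta k$. Hence
\begin{equation}\label{eq_frame}
X',\quad V,\quad [V,X'],\quad [V,[V,X']]
\end{equation}
is a frame on $E$, and its first three members span $\ker\alpha$. It follows that $\DD$ is contact and that $d\pi(V)$ turns in $\DD_y$ with non-zero speed along a ray.
\end{proof}

\begin{remark}
By the lemma, $P$ is locally $J^1(\R,\R)$ and $E$ is locally $J^2(\R,\R)$. The skies are the solutions of a third order ODE with vanishing W\"unschmann invariant \cite{Ch,K}. A Zollfrei structure thus gives such an equation on a closed contact manifold, with all solutions closed.
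\end{remark}

Let $\CC_m$ be the space of smooth functions on $N$ which are positively homogeneous of degree $m$, so that $X\colon\CC_m\to\CC_{m+1}$. Put $\GG=\CC_1\cap\ker X$, and let $\QQ$ be the space of smooth fibrewise quadratic forms on $T^*\hat M$. A superscript $+$ denotes the even part. The period $\tau$ of $X$ has degree $-1$, and $G\mapsto\tau G$ identifies $\GG$ with $C^\infty(P)$. For $F\in\CC_2$ the integral $\oint F\,dt$ over the orbits belongs to $\GG$. Integration by parts gives
\begin{equation}\label{eq_I}
X(IF)=F-\frac1\tau\oint F\,dt,\qquad\mbox{where}\quad IF=\frac1\tau\int_0^\tau t\,F\circ e^{tX}\,dt\in\CC_1.
\end{equation}
The \emph{light ray transform} is the map
$$
R\colon\QQ^+\to\GG^+,\qquad Rq=\oint q\,dt.
$$

A symmetric 2-tensor $h$ on $M$ is an \emph{infinitesimal Zollfrei deformation} if $\oint h(\dot\gamma,\dot\gamma)\,dt=0$ for all null geodesics $\gamma$. Equivalently, the corresponding variation of $p_0$ lies in $\ker R$. The derivative of a Zollfrei deformation has this property, because the energy of a closed null geodesic is zero and is stationary under variations of the curve. We shall prove the following two theorems.

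\begin{theorem}\label{thm_range}
For every Zollfrei metric the range of $R$ is closed and has finite codimension. Moreover, $R$ is surjective in each of the following cases:
\begin{enumerate}
\item[(a)] the null geodesics are orientation reversing loops in $M$;
\item[(b)] a connected finite cover of $M$ has a non-zero conformal Killing field.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm_main}
Let $g_0$ be a Zollfrei metric for which $R$ is surjective. There is a smooth map $h\mapsto g(h)$, defined near $0$ in the Fr\'echet space of infinitesimal Zollfrei deformations, such that all $g(h)$ are Zollfrei metrics and
$$
g(0)=g_0,\qquad \frac{d}{d\epsilon}\Big|_{\epsilon=0}g(\epsilon h)=h.
$$
Each family $\epsilon\mapsto g(\epsilon h)$ is a Zollfrei deformation.
\end{theorem}

\section{Hilbert transform}\label{sec_hilbert}

The constructions of this section apply on $N_p$ for any $p$ close to $p_0$, Zollfrei or not. A smooth function of degree $m$ on $N_p$ has a Fourier expansion $\varrho^m\sum f_n(x)e^{in\theta}$. The \emph{Hilbert transform} $H$ multiplies $f_n$ by $-i\,\mathrm{sgn}(n)$. It is a real operator and interchanges even and odd functions.

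For $m\geq0$ we call a function \emph{polynomial} if $f_n=0$ for $|n|>m$. A polynomial function of degree 2 is the restriction of a unique trace-free element of $\QQ$. Note that $H$ preserves polynomial functions and that $(1+H^2)f=\varrho^mf_0$ is polynomial.

For $m\in\Z$ let $\HH_m$ be the space of complex functions of degree $m$ with $f_n=0$ for $n<-m$. Clearly $\HH_m\HH_{m'}\subset\HH_{m+m'}$.

\begin{lemma}\label{lemma_comm}
We have $X_p\HH_m\subset\HH_{m+1}$. For every $f$ of degree 1 the function $X_pHf-HX_pf$ is polynomial of degree 2.
\end{lemma}
\begin{proof}
Introduce the spinor coordinate $\zeta$ by $\zeta^2=\varrho e^{i\theta}$. The components $\xi(e_a)$ are quadratic in $(\zeta,\bar\zeta)$, and the Lorentz algebra $\mathfrak{so}(1,2)\simeq\mathfrak{sl}(2,\R)$ acts by vector fields linear in $(\zeta,\bar\zeta)$. The field $X_p$ is a combination of the horizontal lifts of $e_a$ with coefficients $\pm2\xi(e_a)$. Therefore its coefficients in the coordinates $(x,\zeta,\bar\zeta)$ are polynomials in $(\zeta,\bar\zeta)$. Now
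$$
\varrho^me^{in\theta}=\zeta^{m+n}\bar\zeta^{\,m-n},
$$
so $\HH_m$ consists of the series without negative powers of $\zeta$. A vector field with polynomial coefficients preserves this property.

For $m\geq 0$ the polynomial functions form the space $\HH_m\cap\bar\HH_m$, hence $X_p$ preserves them. Moreover, $H+i$ sends $\HH_m$ to polynomial functions. Thus, for $f\in\HH_1$,
$$
X_pHf-HX_pf=X_p(H+i)f-(H+i)X_pf
$$
is polynomial. Every real function of degree 1 is the real part of such an $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_range} in case (a)]
In this case the deck transformation maps each orbit of $X$ to itself, so $\GG$ has no non-zero odd elements. Let $F\in\CC_2^+$. Then $HF$ is odd, hence $\oint HF\,dt=0$ and $X(IHF)=HF$. Put
$$
f=-HIHF.
$$
By Lemma \ref{lemma_comm}, $F-Xf$ is the restriction of some $q\in\QQ^+$, and $Rq=\oint F\,dt$. Taking $F=G/\tau$ we obtain any $G\in\GG^+$.
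\end{proof}

\section{Linearisation}\label{sec_lin}

We use the terminology of Hamilton \cite{Ha}. Functions which are homogeneous under $\R_+$ are regarded as functions on the compact quotient. We recall from \cite[II.2]{Ha} that non-linear differential operators, composition, and inversion of diffeomorphisms are smooth tame maps. So is integration over the fibres of a fixed compact fibration. We need the Nash-Moser theorem with quadratic error \cite[III.3.3]{Ha}, in the form used in \cite{AMN}.

\begin{theorem}[Hamilton]\label{thm_NM}
Let $\mathcal E$ and $\mathcal F$ be tame Fr\'echet spaces, let $U\subset\mathcal E$ be open, and let $\Lambda\colon U\to\mathcal F$ be a smooth tame map with $\Lambda(z_0)=0$. Suppose that there are smooth tame families of linear maps $W(z)\colon\mathcal F\to\mathcal E$ and of bilinear maps $Q(z)\colon\mathcal F\times\mathcal F\to\mathcal F$ such that
$$
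D\Lambda(z)W(z)F=F+Q(z)\{\Lambda(z),F\}
$$
for all $z\in U$ and $F\in\mathcal F$. Then there is a smooth map $\Gamma$ from a neighbourhood of $0$ in $\ker D\Lambda(z_0)$ to $\Lambda^{-1}(0)$ with $\Gamma(0)=z_0$ and $D\Gamma(0)v=v$.
\end{theorem}

Our unknowns are a metric and a homogeneous canonical transformation $\chi$ of $T^*M\setminus0$ close to the identity. The graph of $\chi$ gives a Legendrian submanifold of $(T^*M\setminus0)^2/\R_+$ close to the diagonal $S^*M$. By the Legendrian neighbourhood theorem these submanifolds are the 1-jets of small functions $\phi\in C^\infty(S^*M)$. We write $\chi=\chi_\phi$.

A variation of $\phi$ gives $\delta\chi=X_f\circ\chi$, with $f$ homogeneous of degree 1. Evaluating the contact form on the variation of the graph, we see that $f$ is obtained from $\delta\phi$ by multiplication by a nowhere vanishing function and composition with a diffeomorphism. Both are smooth tame functions of $\phi$. Hence we can prescribe $f$ instead of $\delta\phi$.

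For $z=(p,\phi)$ close to $z_0=(p_0,0)$ in $\QQ^+\times C^\infty(S^*M)$ we lift $\chi$ to $T^*\hat M\setminus 0$ and define
$$
\Lambda(z)=p\circ\chi|_N\in\CC_2^+.
$$
If $\Lambda(z)=0$ then $\chi$ maps $N$ onto $N_p$ and preserves the characteristic foliations, so $p$ is Zollfrei. The derivative is
\begin{equation}\label{eq_DL}
D\Lambda(z)(q,f)=(q-X_pf)\circ\chi|_N.
\end{equation}

In the rest of this section a \emph{family} means a smooth tame family of linear maps depending on $z$. For two families we write $L\approx L'$ if $(L-L')(z)u=Q(z)\{\Lambda(z),u\}$ for some smooth tame bilinear $Q$. This relation is preserved by composition with a family on either side.

We first compare $\chi(N)$ with $N_p$. Fix a timelike one-form $\beta$ on $M$. For $\xi$ in a conic neighbourhood of $N$ put $r_p(\xi)=\xi+t\beta$, where $t$ is the small root of $p(\xi+t\beta)=0$. This root is simple, so $t=b_p(\xi)p(\xi)$ with $b_p$ smooth. The map
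$$
\psi=r_p\circ\chi|_N\colon N\to N_p
$$
is a diffeomorphism. It has the same projection to $\hat M$ as $\chi$.

We pull back $X_p$, $V$ and $H$ from $N_p$ by $\psi$, and denote the results by $Y$, $V_z$ and $H_z$. They are smooth tame in $z$. For $H_z$ this follows from the formula
\begin{equation}\label{eq_H}
H_zu=\frac1{2\pi}\int_0^\pi\left(u\circ e^{-sV_z}-u\circ e^{sV_z}\right)\cot\frac s2\,ds,\qquad u\in\CC_0,
\end{equation}
whose integrand is smooth. For $f\in\CC_1$ let $\tilde f$ be the function $f\circ\psi^{-1}\circ r_p$ multiplied by a fixed even cutoff of degree 0 which equals 1 near $N$. Then $\tilde f\circ\chi|_N=f$.

\begin{lemma}\label{lemma_approx}
There is a positive function $c\in\CC_0^+$, smooth tame in $z$ and equal to $1$ at $z_0$, such that
$$
(q-X_p\tilde f)\circ\chi|_N\approx q\circ\psi-Yf,\qquad Yf\approx cXf .
$$
\end{lemma}
\begin{proof}
For any homogeneous function $u$ we have on $N$
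$$
u\circ\psi-u\circ\chi=\Lambda(z)\,(b_p\circ\chi)\int_0^1(\partial_\beta u)\big((1-s)\chi+s\psi\big)\,ds,
$$
where $\partial_\beta$ is the derivative along the fibres in the direction $\beta$. Since $(X_p\tilde f)\circ\psi=Yf$, this proves the first relation.

The function $p\circ\chi-\Lambda(z)\circ r_{p_0}$ vanishes on $N$. Its differential along $N$ is therefore $c\,dp_0$ for some $c$. As $\chi$ is canonical, on $N$ we get
$$
(X_p\tilde f)\circ\chi=X_{p\circ\chi}(\tilde f\circ\chi)=cXf+X_{\Lambda(z)\circ r_{p_0}}(\tilde f\circ\chi).
$$
The last term is bilinear in $\Lambda(z)$ and $f$. Together with the first relation this proves the second.
\end{proof}

The orbits of $V_z$ are mapped by $\chi$ into the fibres of the cotangent bundle, and $\chi$ preserves $\alpha$. Hence they project to Legendrian curves in $P$, even if $\Lambda(z)\neq0$. By Lemma \ref{lemma_contact}, for $z$ near $z_0$ the map $\ell_z=\R_+d\pi(V_z)$ is a covering on each ray.

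Fix an even Euclidean metric on $\DD$. Let $\mu_y$ be the pullback of the angular measure to the ray $\pi^{-1}(y)$ by $\ell_z$, normalised to have mass one. We write $\mu_y=w\,dt$ with $w\in\CC_1^+$, and define families $A\colon\CC_2\to\GG$, $J\colon\GG\to\CC_2$ and $S\colon\GG\to\GG$ by
$$
AF=\oint\frac Fc\,dt,\qquad JG=cwG,\qquad S=AH_zJ.
$$
The maps $A$ and $J$ preserve parity, and $S$ reverses it.

\begin{definition}
A family $L$ with values in $\CC_2$ is \emph{solvable} if $Lu\approx q(u)\circ\psi-Yf(u)$ for some families $q$ and $f$ with values in $\QQ$ and $\CC_1$.
\end{definition}

\begin{proposition}\label{prop_solv}
The families $1-JA$ and $J(1+S^2)$ are solvable. If the restriction of $J$ to $\GG^+$ is solvable, then the conclusion of Theorem \ref{thm_main} holds.
\end{proposition}
\begin{proof}
Write $L\equiv L'$ if $L-L'$ is solvable. This relation is preserved by composition with any family on the right. By Lemma \ref{lemma_comm} it is also preserved by composition with $H_z$ on the left. Moreover $H_z^2\equiv-1$.

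The function $(F-JAF)/c$ has integral zero over all orbits. By \eqref{eq_I} and Lemma \ref{lemma_approx}, $F-JAF=cXf\approx Yf$ with $f=I((F-JAF)/c)$. Thus $1\equiv JA$, and
$$
-J\equiv H_zH_zJ\equiv H_zJAH_zJ\equiv JAH_zJAH_zJ=JS^2.
$$

Assume that $J$ is solvable on $\GG^+$. Then $1\equiv JA\equiv0$ on $\CC_2^+$, that is $F\approx q(F)\circ\psi-Yf(F)$. We can replace $q$ and $f$ by their even parts. By \eqref{eq_DL} and Lemma \ref{lemma_approx}, the family $F\mapsto(q,\tilde f)$ satisfies the hypothesis of Theorem \ref{thm_NM}.

If $q\in\ker R$ and $f=I(q|_N)$, then $(q,\tilde f)\in\ker D\Lambda(z_0)$. The first component of $\Gamma(q,\tilde f)$ is the required Zollfrei metric. Its fibration is the image of $\pi$ under $\chi$, so it depends smoothly on $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} in case (a)]
Here $\GG=\GG^+$. Since $S$ reverses parity, $S=0$ for all $z$, and Proposition \ref{prop_solv} applies.
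\end{proof}

\section{General case}\label{sec_gen}

In general $S$ need not vanish. We shall show that it is compact, because the singularities contributed by skies with opposite tangent directions cancel. We identify $\GG$ with $C^\infty(P)$, fix an even smooth positive measure on $P$, and denote the Sobolev norms by $\|\cdot\|_n$.

\begin{proposition}\label{prop_est}
There are an integer $r$ and a neighbourhood of $z_0$ on which
\begin{eqnarray}
\|SG\|_0&\leq& C\|G\|_0^{9/10}\|G\|_{-1}^{1/10},\label{eq_est0}\\
\|SG\|_n&\leq&\varepsilon\|G\|_n+C_{n,\varepsilon}(1+\|z\|_{n+r})\|G\|_0\label{eq_estn}
\end{eqnarray}
for all $n\geq1$ and $\varepsilon>0$. The transpose $S^t$ satisfies the same estimates. In particular, $S$ and $S^t$ are compact on the Sobolev space of each integer order $n\geq0$.
\end{proposition}
\begin{proof}
By \eqref{eq_H},
\begin{equation}\label{eq_S}
SG(y)=\int_{\pi^{-1}(y)}d\mu_y(e)\ \pv\int_{-\pi}^{\pi}m(e,s)\,G\big(\pi(e^{sV_z}e)\big)\cot\frac s2\,ds .
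\end{equation}
Here $m(e,s)=-\nu(e^{sV_z}e)/(2\pi\nu(e))$, with $\nu=cw\,\tau^{-1}(\varrho\circ\psi)^{-2}$. We shall only use that $m$ is smooth tame in $z$ and that $m(e,0)$ is constant. The substitution $e'=e^{sV_z}e$ shows that $S^t$ has the same form. We split \eqref{eq_S} into a part supported near $s=0$ and a part with a smooth amplitude.

Consider the first part, localised to a Darboux chart of $P$ as in Appendix \ref{ap}. By means of $\ell_z$ we parametrise the ray over $y$ by the angle $\vartheta\in\R/2\pi d\Z$ of $d\pi(V_z)$ in the frame $Z_1,Z_2$ of the appendix, where $d$ is the degree of the covering. We rescale $s$ linearly so that the projected skies $\gamma(y,\vartheta,s)$ have initial velocity $\cos\vartheta\,Z_1+\sin\vartheta\,Z_2$. The operator becomes
$$
\int d\vartheta\ \pv\int a(y,\vartheta,s)\,G(\gamma(y,\vartheta,s))\,\frac{ds}{s}.
$$
The angular measure is invariant under $v\mapsto-v$, so $a(y,\vartheta,0)$ has period $\pi$ in $\vartheta$. We substitute $(\vartheta,s)\mapsto(\vartheta+\pi,-s)$ and take the mean of the two expressions. The result is $\frac12TG$, where $T$ is the operator of Lemma \ref{lemma_radon} for
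$$
(a^1,\gamma^1)=(a,\gamma),\qquad (a^0,\gamma^0)(y,\vartheta,s)=(a,\gamma)(y,\vartheta+\pi,-s).
$$
Thus the first part satisfies \eqref{eq_est0}.

The $L^2$ norm of the second part is at most $C\|K(G\circ\pi)\|_{L^2(E)}$, where $K$ is an integral operator along the skies with a smooth kernel. Let $\kappa$ be a member of a fine partition of unity on $E$, and put $u=G\circ\pi$. Then
$$
\|K(\kappa u)\|^2_{L^2(E)}=\int_Eu(e)\int b(e,s)\,u(e^{sV_z}e)\,ds\,de,
$$
where $b$ is smooth and quadratic in the kernel of $K$. Since the circle action is free, $b$ is supported near $s=0$. The right hand side has the form $\int_PG\cdot TG$, with $a^0=0$ and $a^1$ divisible by $s$. By Lemma \ref{lemma_radon} it is at most $C\|G\|_0^{9/5}\|G\|_{-1}^{1/5}$. This proves \eqref{eq_est0}. For both parts the bound is linear in a fixed $C^k$ norm of the amplitudes.

Now differentiate $n$ times with respect to $y$, using partitions of unity to work in charts. We obtain operators of the same two types applied to derivatives of $G$ of order $j\leq n$. The equality $a^0=a^1$ at $s=0$ persists, because $\gamma^0=\gamma^1=y$ there. The new amplitudes are sums of products
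$$
\partial^{k_0}a\ \partial^{k_1}\gamma\cdots\partial^{k_j}\gamma,\qquad k_1,\ldots,k_j\geq1,\quad k_0+\cdots+k_j=n.
$$
By interpolation their $C^k$ norms are at most $C_n(1+\|z\|_{n-j+r})$, with $r$ independent of $n$, on a neighbourhood where $\|z\|_r$ is bounded.

The terms with $j=n$ are therefore bounded by $C_n\|G\|_n^{9/10}\|G\|_{n-1}^{1/10}$. Those with $j<n$ are bounded by
$$
C_n(1+\|z\|_{n-j+r})\|G\|_j\leq C'_n\|G\|_n^{j/n}\big((1+\|z\|_{n+r})\|G\|_0\big)^{1-j/n}.
$$
Interpolation and Young's inequality give \eqref{eq_estn}. Compactness follows from Rellich's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_range}]
We work at $z=z_0$. The operator $1+S^2$ is Fredholm of index zero on the even part of each Sobolev space of order $n\geq0$. As $n$ grows, its kernel can only decrease and the annihilator of its range can only increase. The two have equal dimensions, so neither depends on $n$. In particular the kernel is smooth. By the same argument the kernel $\mathcal Z$ of the transpose is smooth, and $(1+S^2)\GG^+=\GG^+\cap\mathcal Z^\perp$.

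At $z_0$ the relation $\approx$ is an equality. Proposition \ref{prop_solv} gives $J(1+S^2)G=q-Xf$, with $q$ even if $G$ is even. Applying $A$ we get $(1+S^2)G=Rq$. Hence the range of $R$ contains $\GG^+\cap\mathcal Z^\perp$, and it is closed and of finite codimension.

Assume (b) and suppose that $R$ is not surjective. Then some non-zero $u_0\in\mathcal Z$ is orthogonal to its range. There is a unique $u\in\CC_{-3}$ such that
$$
\Big\langle u_0,\oint F\,dt\Big\rangle=\int_{\{\varrho=1\}}Fu\ d\theta\,d\mathrm{vol},\qquad F\in\CC_2,
$$
and $u\neq0$. This functional annihilates $X\CC_1$ and $\QQ$.

The field $X$ preserves the Liouville measure $d\varrho\,d\theta\,d\mathrm{vol}$ on $N$. By homogeneity, every element of $X\CC_{-2}$ has integral zero over $\{\varrho=1\}$. Integration by parts then gives $Xu=0$. Since $\QQ$ is annihilated, the Fourier coefficients of $u$ with $|n|\leq2$ vanish. Thus $u=u_++\bar u_+$ with $u_+\in\HH_{-3}$. We have $\HH_{-2}\cap\bar\HH_{-2}=0$, so Lemma \ref{lemma_comm} yields $Xu_+=0$.

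We pass to a connected finite cover of a component of $\hat M$ which carries a non-zero conformal Killing field. The field defines a real function $k$, linear in $\xi$, with $Xk=0$ on $N$. Then $v=k^3u_+$ belongs to $\HH_0$ and is constant on the rays. So $v$ is a smooth function on $P$, and its restriction to each sky extends holomorphically to the unit disc in the variable $e^{i\theta}$.

We claim that $v$ is constant. Suppose that $|v|$ attains a positive maximum at $y\in P$, and let $e\in\pi^{-1}(y)$. By the Hopf lemma and the Cauchy-Riemann equations, either $v$ is constant on the sky through $e$, or $V(\arg v)(e)>0$. By Lemma \ref{lemma_contact}, the linear form $d(\arg v)$ is therefore non-negative on all of $\DD_y$, so it vanishes there. Hence $v$ is constant on every sky meeting the ray $\pi^{-1}(y)$. It follows that $\{v=v(y)\}\subset E$ is both a union of rays and a union of skies. By \eqref{eq_frame} and Chow's theorem it is the whole of $E$.

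On a sky, with $\lambda=e^{i\theta}$, we have $k=\lambda^{-1}(a\lambda^2+b\lambda+\bar a)$, and $\lambda^{-3}u_+$ is holomorphic in the disc. The polynomial $a\lambda^2+b\lambda+\bar a$ has a zero in the closed unit disc. So the constant $v$ is zero. A non-zero conformal Killing field does not vanish on any open set, hence $u_+=0$. This contradicts $u\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $G_1,\ldots,G_l$ be a basis of the kernel of $1+S^2$ on $\GG^+$ at $z_0$. Since $R$ is surjective, we can choose $q_1,\ldots,q_l\in\QQ^+$ such that the $Rq_i$ span a complement to the range of this operator. Define
$$
B_zG=(1+S^2)G+\sum_{i=1}^l\langle G,G_i\rangle\,A(q_i\circ\psi),\qquad G\in\GG^+.
$$
Then $B_{z_0}$ is invertible on $L^2$. The family $JB_z$ is solvable by Proposition \ref{prop_solv}, because $JA(q_i\circ\psi)\equiv q_i\circ\psi\equiv0$. It remains to show that $B_z$ has a smooth tame inverse, for then $J=JB_zB_z^{-1}$ is solvable on $\GG^+$.

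First, $\|G\|_0\leq C\|B_zG\|_0$ for $z$ near $z_0$. Otherwise there are $z_j\to z_0$ and unit vectors $G^j$ with $B_{z_j}G^j\to0$. We may assume that $G^j\to G$ weakly in $L^2$, and so $\|G^j-G\|_{-1}\to0$. The operators $S_{z_j}$ are uniformly bounded and converge to $S_{z_0}$ on smooth functions. Together with \eqref{eq_est0} this gives $S_{z_j}G^j\to S_{z_0}G$ in $L^2$. It follows that $(B_{z_j}-1)G^j\to(B_{z_0}-1)G$. Hence $G^j\to G$ in $L^2$ and $B_{z_0}G=0$, a contradiction.

On every Sobolev space of integer order $n\geq 0$ the operator $B_z$ is thus injective and of index zero. So it is invertible there, and also on $\GG^+$. Taking $\varepsilon$ small in \eqref{eq_estn} we get the tame estimate
$$
\|G\|_n\leq C_n\big(\|B_zG\|_n+(1+\|z\|_{n+r})\|B_zG\|_0\big),
$$
after increasing $r$ if necessary. The identity $B_z^{-1}-B_{z'}^{-1}=B_z^{-1}(B_{z'}-B_z)B_{z'}^{-1}$ shows that the inverse is continuous. A continuous tame inverse of a smooth tame family is smooth tame \cite[I.5.3.1, II.3.1.1]{Ha}.
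\end{proof}

\begin{remark}
We do not know whether $R$ is surjective for every Zollfrei metric. Also, Theorem \ref{thm_main} does not assert that every Zollfrei metric near $g_0$ is of the form $g(h)$.
\end{remark}

\section{Examples}\label{sec_ex}

\begin{corollary}\label{cor_ex}
Every infinitesimal Zollfrei deformation is tangent to a Zollfrei deformation for each of the following:
\begin{enumerate}
\item the space $M_{2,1}$ and its finite covers;
\item the metrics $-dt^2+g_Z$ on $S^2\times\R/2\pi n\Z$, where $g_Z$ is a Zoll metric with geodesics of length $2\pi$;
\item Suhr's Zollfrei metrics \cite{S} on non-trivial circle bundles over closed oriented surfaces.
\end{enumerate}
\end{corollary}
\begin{proof}
In the first two cases $\partial_t$ is a Killing field, and in the third the circle action is isometric. Theorems \ref{thm_range} and \ref{thm_main} apply. The space $M_{2,1}$ also satisfies (a), since the antipodal map reverses the orientation of $S^2$.
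\end{proof}

For example, let $Y_l$ be a spherical harmonic of degree $l$, and let $\omega>l$ be an integer with $\omega+l$ even. The tensor $\cos(\omega t)Y_l\,dt^2$ is defined on $M_{2,1}$. On a great circle $Y_l$ is a trigonometric polynomial of degree at most $l$, so the integrals of this tensor over null geodesics vanish. It is therefore tangent to a Zollfrei deformation.

We call an infinitesimal deformation \emph{trivial} if it has the form $\mathcal L_Zg_0+ug_0$ for a vector field $Z$ and a function $u$.

\begin{proposition}\label{prop_inf}
For every Zollfrei metric the infinitesimal Zollfrei deformations modulo the trivial ones form an infinite-dimensional space. If $g_0$ is conformally flat, then some of them have non-zero linearised Cotton tensor.
\end{proposition}
\begin{proof}
Let $\varphi$ be a function with timelike differential on an open set. Take any finite-dimensional space of trace-free symmetric tensors $b$, compactly supported in this set, with $b(\nabla\varphi,\cdot)=0$. Put $h_\lambda=\cos(\lambda\varphi)\,b$ for positive integers $\lambda$.

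The phase $\varphi$ is not stationary along null geodesics, so the light ray transform of $h_\lambda$ tends to zero in $C^\infty$. The range of $R$ is closed. By the open mapping theorem there are tensors $k_\lambda\to0$ in $C^\infty$, which can be chosen linear in $b$, such that $h_\lambda-k_\lambda$ is an infinitesimal Zollfrei deformation.

Suppose that $h_\lambda-k_\lambda=\mathcal L_Zg_0+ug_0$ for arbitrarily large $\lambda$ and some $b$ of norm one, depending on $\lambda$. The conformal Killing operator has injective symbol. Subtracting from $Z$ a conformal Killing field, we may therefore assume that $\|Z\|_0\leq C\|h_\lambda-k_\lambda\|_{-1}\to0$. The divergence $\mathrm{div}\,h_\lambda=\cos(\lambda\varphi)\,\mathrm{div}\,b$ is bounded, so
$$
\int_M\langle h_\lambda-k_\lambda,h_\lambda\rangle=-2\int_M\langle Z,\mathrm{div}\,h_\lambda\rangle\longrightarrow0.
$$
But $b$ is a tensor on spacelike planes, and the left hand side is bounded below by a positive constant. This contradiction proves the first statement.

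The leading term of the linearised Cotton tensor of $h_\lambda-k_\lambda$ is a non-zero constant times
$$
\lambda^3\sin(\lambda\varphi)\,p_0(d\varphi)\,(\varphi_ib_{jk}-\varphi_jb_{ik}).
$$
It does not vanish identically, which proves the second statement.
\end{proof}

Green \cite{Gr} proved that a Riemannian 2-sphere is round if the geodesics from each point all meet again at their first conjugate point. In other words, a static metric $-dt^2+g$ on $S^2\times\R$ whose light cones all refocus in this way is the standard one up to scale. Without the static assumption there is no such rigidity.

\begin{corollary}\label{cor_focus}
There are globally hyperbolic metrics on $S^2\times\R$, arbitrarily $C^\infty$-close to $-dt^2+g_{S^2}$ and not conformally flat, with the following property. For every event $x$, all future null geodesics from $x$ pass through $\sigma(x)$, and this is their first conjugate point.
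\end{corollary}
\begin{proof}
On $M_{2,1}$ take an infinitesimal Zollfrei deformation $h$ with non-zero linearised Cotton tensor. For small $\epsilon\neq0$ the Zollfrei metric $g(\epsilon h)$ is not conformally flat. Its lift to $S^2\times\R$ has $t$ as a Cauchy time function.

The closed null geodesics of $g(\epsilon h)$ are homotopic to those of $g_0$. Hence their lifts join $x$ to $\sigma(x)$, with $\sigma$ as in \eqref{eq_mink}. Two points of a ray $y$ are conjugate exactly when their projected skies are tangent at $y$. For $g_0$ the tangent line of the projected sky runs once through the projective line of $\DD_y$ between $x$ and $\sigma(x)$. By Lemma \ref{lemma_contact} this is a covering map for every metric of the deformation, and its degree is constant. So there are no conjugate points before $\sigma(x)$.
\end{proof}

\begin{remark}
For $M_{2,1}$ the manifold $P$ is $\R P^3$ and the skies are the Legendrian lines. The metrics of Corollary \ref{cor_focus} therefore give third order equations on $\R P^3$ with vanishing W\"unschmann invariant and with all solutions closed, which are not contact equivalent to $x'''=0$.
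\end{remark}

\appendix

\section{Appendix: a singular Radon transform}\label{ap}

We regard $\R^3$ as the Heisenberg group, with product and dilations
$$
y\cdot y'=(y_1+y_1',\,y_2+y_2',\,y_3+y_3'+y_1y_2'-y_2y_1'),\qquad D_\delta y=(\delta y_1,\delta y_2,\delta^2y_3).
$$
The kernel of the left invariant contact form $dy_3-y_1dy_2+y_2dy_1$ is spanned by $Z_1=\partial_1-y_2\partial_3$ and $Z_2=\partial_2+y_1\partial_3$.

Fix bounded open sets $\Omega'\Subset\Omega$, an integer $d\geq 1$ and $s_1>0$. Let $\gamma^i(y,\vartheta,s)$, $i=0,1$, be smooth maps to $\R^3$, defined for $y\in\Omega$, $\vartheta\in\R/2\pi d\Z$ and $|s|<s_1$. We assume that they are Legendrian as curves in $s$ and that
$$
\gamma^i(y,\vartheta,0)=y,\qquad \partial_s\gamma^i(y,\vartheta,0)=\cos\vartheta\,Z_1+\sin\vartheta\,Z_2.
$$

\begin{lemma}\label{lemma_radon}
There are an integer $k$ and constants $s_0,C>0$ with the following property. If $a^0$ and $a^1$ are smooth, supported in $\{y\in\Omega',\ |s|\leq s_0\}$ and equal at $s=0$, then
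$$
TG(y)=\iint\left(a^1\,G\circ\gamma^1-a^0\,G\circ\gamma^1_{\phantom{1}}\!\!\Big|_{\gamma^1=\gamma^0}\right)\frac{ds}{s}\,d\vartheta
=\iint\left(a^1G(\gamma^1)-a^0G(\gamma^0)\right)\frac{ds}{s}\,d\vartheta
$$
satisfies
$$
\|TG\|_0\leq C\left(\|a^0\|_{C^k}+\|a^1\|_{C^k}\right)\|G\|_0^{4/5}\|G\|_{-1}^{1/5}.
$$
The integer $k$ is absolute, and $s_0$ and $C$ depend on $\g\!\gamma^i$ only through a bound for their $C^k$ norms.
\end{lemma}
\begin{proof}
We may assume that the $C^k$ norms of $a^i$ are at most one. Choose $\kappa$ supported in $\frac12\leq|t|\leq2$ such that $\sum_\delta\kappa(s/\delta)=1$ for $s\neq0$, where $\delta$ runs over the powers of 2. This gives $T=\sum_{\delta\leq2s_0}T_\delta$. We shall prove
\begin{equation}\label{eq_two}
\|T_\delta G\|_0\leq C\min\left(\delta^{1/2}\|G\|_0,\ \delta^{-2}\|G\|_{-1}\right).
\end{equation}
Summation over $\delta$, split at $\delta^{5/2}=\|G\|_{-1}/\|G\|_0$, then gives the lemma.

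Write $\gamma^i=y\cdot\eta^i(y,\vartheta,s)$. The first two components of $\eta^i$ are $s(\cos\vartheta,\sin\vartheta)+O(s^2)$. The Legendrian condition reads $\partial_s\eta_3=\eta_1\partial_s\eta_2-\eta_2\partial_s\eta_1$, so $\eta^i_3=O(s^3)$. Consequently
$$
D_{1/\delta}\,\eta^i(y,\vartheta,\delta t)=(t\cos\vartheta,t\sin\vartheta,0)+O(\delta)
$$
in $C^{k-3}$, for $|t|\leq2$.

Tile $\R^3$ by the boxes $L(B)$, where $B$ is the unit cube, $L(x)=D_\delta(n\cdot x)$ and $n\in\Z^3$. For any fixed bounded set $B'$ the sets $L(B')$ have bounded overlap. Consider a box meeting $\Omega'$ and put $u=G\circ L$. On $B$ we have $(T_\delta G)\circ L=(A^1-A^0)u$, where
$$
A^iu(x)=\iint b^i(x,\vartheta,t)\,u(\Phi^i(x,\vartheta,t))\,dt\,d\vartheta.
$$
The amplitudes $b^i$ are bounded in $C^k$ and supported in $\frac12\leq|t|\leq2$. They satisfy $b^1-b^0=O(\delta)$. Moreover,
$$
\Phi^i=x\cdot(t\cos\vartheta,t\sin\vartheta,0)+O(\delta)\quad\mbox{in } C^{k-3}.
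$$
All the $\Phi^i$ take values in a fixed bounded set, so we may multiply $u$ by a fixed cutoff.

For $\delta=0$ the operator $A^i$ integrates over a part of the plane
$$
x_3'-x_3-x_1x_2'+x_2x_1'=0
$$
in the variable $x'$. The rotational curvature of this family, that is the bordered determinant of mixed derivatives of the defining function, equals $\pm1$. After a partition of unity in $\vartheta$, the same non-degeneracy holds uniformly for small $\delta$.

An averaging operator over surfaces in $\R^3$ with non-vanishing rotational curvature gains one derivative in $L^2$, and so does its adjoint. The bound depends on finitely many derivatives of the data and on a lower bound for the curvature \cite[Chapter XI, \S3]{St}. This fixes $k$ and gives
\begin{equation}\label{eq_A1}
\|A^iu\|_{L^2(B)}\leq C\|u\|_{-1}.
\end{equation}

For fixed $(\vartheta,t)$ the maps $x\mapsto(1-\epsilon)\Phi^0+\epsilon\Phi^1$, $0\leq\epsilon\leq1$, are $C^1$-close to a right translation. They are therefore injective on $B$, with Jacobians close to one. The fundamental theorem of calculus in $\epsilon$ gives
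\begin{equation}\label{eq_A2}
\|(A^1-A^0)u\|_{L^2(B)}\leq C\delta\|u\|_1.
\end{equation}
Interpolating between \eqref{eq_A1} and \eqref{eq_A2} we get $\|(A^1-A^0)u\|_{L^2(B)}\leq C\delta^{1/2}\|u\|_0$. Summing the squares over the boxes proves the first bound in \eqref{eq_two}.

For the second bound write $G=G_0+\sum_j\partial_jG_j$ with $\|G_j\|_0\leq C\|G\|_{-1}$. The map $L$ is affine, and the linear part of its inverse is $O(\delta^{-2})$. Hence the norm of the truncated function $u$ in \eqref{eq_A1} is at most $C\delta^{-2}\sum_j\|G_j\circ L\|_{L^2(B')}$, for a fixed bounded set $B'$. We sum the squares over the boxes again.
\end{proof}

\end{document}
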